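# Rapid phase ordering on random regular graphs at every low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Glauber dynamics for the ferromagnetic Ising model on a random $d$-regular graph. For every $d\ge3$ and every $\beta>\beta_c(d)$, the dynamics started from any sufficiently biased configuration reaches the plus phase in total variation in the optimal time $O(\log n)$. For large $d$ and $(1+\eta)\beta_c\le\beta\le c_\eta\log d/\sqrt d$, no bias is needed: from every initial state the dynamics reaches a mixture of the two phases in time $O(\log n)$. In particular, it mixes in that time from a uniformly random state.

## 1. Introduction

Let $G=(V,E)$ be a uniformly random $d$-regular graph on $n$ vertices. On $\{\pm1\}^V$ define
$$\pi(\sigma)\propto\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v\Big),\qquad m(\sigma)=\frac1n\sum_v\sigma_v,\qquad \pi^\pm=\pi(\,\cdot\mid\pm m\ge0).$$
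The Glauber dynamics $(X_t)$ resamples each spin at rate one. For $\beta>\beta_c=\operatorname{artanh}\frac1{d-1}$ its worst-case mixing time is exponential in $n$. We write $\|\cdot\|$ for total variation distance, and "w.h.p." refers to $G$ as $n\to\infty$.

Call a bias $\epsilon$ **sufficient** for $(d,\beta)$ if for every $k$ there is $C$ such that w.h.p.
$$\|\mathbb P_x(X_t\in\cdot)-\pi^+\|\le n^{-k}\quad\text{whenever } m(x)\ge\epsilon\text{ and } C\log n\le t\le e^{n/C}.$$

### Previous results

The bounds on sufficient bias below were stated with $k=10$.

- Gheissari and Sinclair [GS] proved $O(\log n)$ convergence from the all-plus state for large $\beta$.
- Gheissari, Sly and Sohn [GSS] proved that some $\epsilon<1$, of order $\max\{d^{-1/2},(\beta d)^{-1}\}$, is sufficient when $d\ge7$ and $\beta\ge C\log d/d$. They left $3\le d\le6$ open.
- Li and Sly [LS] reached $d\ge7$ and $\beta\ge C/d$, for a large constant $C$.
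- Paliy and Sohn [PS] showed that $\epsilon=2\beta$ is sufficient for large $d$ and $C/d\le\beta\le1/(16\sqrt d)$, again with $C$ large.
- Galanis and Štefankovič [GŠ] covered all $d\ge3$ and $\beta>\beta_c$, but from monochromatic states and in time $n^{1/2+o(1)}$, that is, $n^{3/2+o(1)}$ updates.
- From a uniformly random state, Gheissari, Perkins and Yap [GPY] proved mixing in subexponential time for $\beta<1/(8\sqrt{d-1})$.

### New results

**Theorem 1.**

(a) For every $d\ge3$ and every $\beta>\beta_c(d)$, some $\epsilon<1$ is sufficient.

(b) For every $\eta>0$ there is $C_\eta$ such that $C_\eta\min\{\beta,d^{-1/2}\}$ is sufficient whenever $\beta\ge(1+\eta)\beta_c(d)$.

(c) For every $d\ge3$ there are $\beta_1(d)$ and $\epsilon_1(d)<1$ such that $\epsilon_1(d)$ is sufficient for all $\beta\ge\beta_1(d)$.

Part (a) covers all degrees and the whole low-temperature regime, and the order $\log n$ is optimal (Section 5.3). The time bound is new in this range even from the all-plus state. Parts (b) and (c) together contain the Ising theorem of [GSS].

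**Theorem 2 (no bias).** For every $\eta>0$ there are $d_0$ and $c_\eta>0$ such that the following holds for $d\ge d_0$ and $(1+\eta)\beta_c\le\beta\le c_\eta\log d/\sqrt d$. For every $k$ there is $C$ such that w.h.p., for **every** $x$,
$$\big\|\mathbb P_x(X_t\in\cdot)-w(x)\pi^+-(1-w(x))\pi^-\big\|\le n^{-k},\qquad C\log n\le t\le e^{n/C},$$
for some weights $w(x)=1-w(-x)\in[0,1]$. From any flip-invariant initial law, including the uniform one, the dynamics is within $n^{-k}$ of $\pi$ for all $t\ge C\log n$.

Both theorems rest on the following criterion, where $m_*$ is the spontaneous magnetization of the $d$-regular tree.

**Theorem 3.** Let $d\ge3$ and $\beta>\beta_c$. There are $\gamma_*,T_0>0$ such that for every $k$ there is $C$ with the following property w.h.p. For all $x$, all $s\ge T_0$ and all $t\in[s+C\log n,e^{n/C}]$,
$$\|\mathbb P_x(X_t\in\cdot)-\pi^+\|\le\mathbb P_x\big(m(X_s)<m_*-\gamma_*\big)+n^{-k}.$$

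We do not treat the Potts model, which [GSS] also covers. We also do not obtain the explicit constant or the modified log-Sobolev inequality of [PS].

### Method

We condition $\pi^+$ on a set of minus spins, called *pins*. A suitable block update removes a pin and, in the sense of stochastic domination, creates very few new ones. Small subgraphs of $G$ are nearly forests, so a fixed fraction of the pins can be removed in this way. This gives a subcritical dual Markov chain, whose exponential moments yield Theorem 3. For Theorem 2 we show that the geometric mean of the influences grows exponentially while the magnetization is small. This is a Bakry–Émery type computation run in the opposite direction.

We borrow several ideas:

- censoring [PW], combined with block updates as in [MS];
- contraction and doubly exponential concentration in the plus phase on trees [MSW, CM];
- the duplicate variables of Percus and Lebowitz, also used in [PS];
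- Holley's free energy argument, and magnetization drift estimates like those in [GSS, PS].

The weight in Section 4 is modelled on Hrushovski's predimension.

## 2. Preliminaries

Fix $d\ge3$ and $\beta>\beta_c$. Put $b=d-1$ and $\theta=\tanh\beta$, so that $b\theta>1$. Constants $c,C>0$ never depend on $n$, and $n$ is always large.

Let $E_B$ be conditional expectation under $\pi$ given the spins outside $B$. Put $\mathcal L_B=\sum_{v\in B}(E_v-I)$, $\mathcal L=\mathcal L_V$ and $P_t=e^{t\mathcal L}$. The operators $E_B$ and $P_t$ preserve monotonicity of functions. Let $\chi_v=\mathbf 1\{\sigma_v=-1\}$.

**The tree recursion.** Let
$$\varphi(h)=\operatorname{artanh}(\theta\tanh h)=\frac12\int_{-\beta}^{\beta}\tanh(h+z)\,dz,\qquad\Gamma=b\varphi .$$
The function $\varphi$ is odd, increasing, and strictly concave on $[0,\infty)$, with $|\varphi|\le\beta$ and $\varphi'\le\varphi'(0)=\theta$. So $\Gamma$ has a unique positive fixed point $h_*$, which attracts $(0,\infty]$, and $\Gamma'(h_*)<1$. We have $m_*=\tanh(d\varphi(h_*))$. Fix $a\in(0,h_*)$ with
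$$\kappa:=\varphi'(a)<1/b,$$
and note that $\Gamma(a)>a$.

In a $b$-ary tree, the field induced at $z$ by the spins $j$ levels below it is given by
$$h^0_z=\infty\cdot\sigma_z,\qquad h_z^{j+1}=\sum_{y\text{ child of }z}\varphi(h^j_y).$$
Let $m_r$ be the magnetization at the centre of the radius-$r$ ball of the $d$-regular tree with plus boundary. Then $m_r\downarrow m_*$.

**Edwards–Sokal coupling** [Gr]. Given the spins, open each monochromatic edge independently with probability $p=1-e^{-2\beta}$. In zero field the following hold.

- Given the open edges, the open clusters have independent fair signs.
- Given all other edges, an edge is open with probability at least $p/(2-p)=\theta$.
- Given the edges outside a radius-$r$ ball that is a tree, its centre is joined to its boundary with probability at most $m_r$.

**The graph.** We use finitely many instances of the following standard facts. Each holds w.h.p., for any fixed $\gamma>0$ and $r$.

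- **(G1)** Every set $U$ with $|U|\le\delta(\gamma,d)\,n$ spans at most $(1+\gamma)|U|$ edges [HLW, §4.6].
- **(G2)** All but $o(n)$ balls of radius $r$ are trees.
- **(G3)** $\pi\big(\big||m|-m_*\big|>\gamma\big)\le e^{-c(\gamma)n}$.
- **(G4)** All nontrivial adjacency eigenvalues have modulus at most $2\sqrt d$ [Fr].

We recall why (G3) holds. Let $\xi$ be a symmetric law on $\{\pm1\}^2$ with marginal $\xi_1$. In the configuration model, spin configurations with edge statistics $\xi$ contribute $e^{n\Psi(\xi)+O(\log n)}$ to the expected partition function. Here, with $\mathsf H$ denoting entropy,
$$\Psi(\xi)=\frac d2\Big(\beta\sum_{s,t}st\,\xi(s,t)+\mathsf H(\xi)\Big)-b\,\mathsf H(\xi_1).$$
The maximizers of $\Psi$ are interior. Hence they have the form $\xi\propto e^{\beta st+h(s+t)}$ with $h=\Gamma(h)$. The point $h=0$ is not a maximizer: along $\xi=\frac14(1+z(s+t)+\theta st)$, the second derivative at $z=0$ is $(b\theta-1)/(1+\theta)>0$. So the maximizers have magnetization $\pm m_*$. Ruozzi's Bethe lower bound [Ru] shows that the partition function of every $d$-regular graph is at least $e^{n\max\Psi}$. Markov's inequality now gives (G3).

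**Lemma 4.** Let $\sigma,\sigma'$ be independent samples of a finite ferromagnetic Ising model with arbitrary finite fields, and let $f,g$ be decreasing. Then
$$\mathbb E\big[(f(\sigma)-f(\sigma'))(g(\sigma)-g(\sigma'))\mid\sigma+\sigma'\big]\ge0 .$$
If the graph is connected, then $\operatorname{Cov}(f,g)\ge c\,\operatorname{osc}f\,\operatorname{osc}g$, where $\operatorname{osc}=\max-\min$ and $c>0$ depends only on the model.

*Proof.* Given $\sigma+\sigma'$, the vector $\tau=(\sigma-\sigma')/2$ is a zero-field Ising model at inverse temperature $2\beta$ on the disagreement set. Both differences are odd decreasing functions of $\tau$. Given the open clusters of $\tau$, they are mean-zero decreasing functions of independent signs, so Harris's inequality applies. If the graph is connected, then with positive probability all sites disagree and form one cluster. The product then equals $\operatorname{osc}f\,\operatorname{osc}g$. ∎

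Fix $c_0>0$ with $\pi(||m|-m_*|>m_*/4)\le e^{-4c_0n}$. **We write $\approx$, $\lesssim$, $\gtrsim$ for relations that hold up to an additive error $n^{O(1)}e^{-2c_0n}$.** Test functions are bounded by constants.

If $|B|\le m_*n/2$, the events $\{m\ge0\}$ and $\{\sum_{v\notin B}\sigma_v\ge0\}$ differ by a set of $\pi$-measure at most $e^{-4c_0n}$. Hence, for $|f|,|g|\le1$,
$$|\pi^+(fE_Bg)-\pi^+(gE_Bf)|\le4e^{-4c_0n}.\tag{1}$$
In particular, $\|\pi^+P_t-\pi^+\|\le4nte^{-4c_0n}$.

For $S\subseteq V$, put $\pi_S=\pi^+(\,\cdot\mid\sigma_S\equiv-1)$.

**Lemma 5.** There are $C_0\ge1$ and $\delta_0>0$ with the following properties. Let $|A|\le\delta_0n$ and $\mu=\pi^+(\,\cdot\mid\sigma_A=\xi)$, and let $B$ have bounded size.

1. $\pi^+(\sigma_A=\xi)\ge e^{-C_0|A|}\ge e^{-c_0n}$, and $\mu(\sigma_v=\pm1)\ge e^{-C_0}$ for $v\notin A$.
2. If $B\cap A=\emptyset$, then $\mu(fE_Bg)\approx\mu(gE_Bf)$.
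3. $\operatorname{Cov}_\mu(f,g)\gtrsim0$ for decreasing $f,g$.
4. $\mu(g)\lesssim\pi_A(g)$ for decreasing $g$. Hence $\pi_S(g)\lesssim\pi_A(g)$ for $S\subseteq A$.
5. $\pi_A(E_Bg)\lesssim\pi_A(g)$ for decreasing $g$.

*Proof.* Put $q=(1+e^{2\beta d})^{-1}$, $e^{-C_0}=q/2$ and $\delta_0=\min\{c_0/C_0,m_*/2\}$. All single-site conditional probabilities of $\pi$ are at least $q$. So (1) gives items 1 and 2.

For item 3, the quantity $2\pi(m\ge0,\sigma_A=\xi)^2\operatorname{Cov}_\mu(f,g)$ is the $\pi\otimes\pi$-integral of the product in Lemma 4 over
$$\{\sigma_A=\sigma'_A=\xi,\ m(\sigma)\ge0,\ m(\sigma')\ge0\}.$$
Replacing the last two conditions by $m(\sigma)+m(\sigma')\ge m_*$ costs $O(e^{-4c_0n})$. The new event is determined by $\sigma+\sigma'$, so the new integral is nonnegative. Now divide, using item 1.

For item 4, change the plus coordinates $v$ of $\xi$ to minus one at a time. At each step apply items 1 and 3 to $g$ and $\chi_v$, conditioning on $A\setminus\{v\}$.

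For item 5, let $\chi_A=\prod_{v\in A}\chi_v$. Lemma 4 gives $E_B(\chi_Ag)\ge E_B(\chi_AE_Bg)$ pointwise. Integrate against $\pi^+$, use (1), and divide by $\pi^+(\chi_A)$. ∎

## 3. Pins do not destroy the plus phase

Let $\mathcal C(U)$ be the union of the open minus clusters that meet $U$.

**Lemma 6.** There is $C_1=C_1(d,\beta)$ such that $\mathbb E_{\pi_S}|\mathcal C(U)|\le C_1(|S|+|U|)$ for all $U$ and all $|S|\le\delta_0n$.

*Proof.* Choose $\gamma>0$ with $\theta(b-\gamma)>1+\gamma$, and take $\delta$ from (G1).

*Small clusters.* Under $\pi$, explore the open clusters of a fixed set $U'$ one edge at a time. Suppose their union has $k\le\delta n$ vertices. By (G1), at least $(b-\gamma)k$ edges are examined and at most $(1+\gamma)k$ are found open. Each examined edge is open with conditional probability at least $\theta$. By Chernoff's bound, this event has probability at most $e^{-ck}$.

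*Large minus clusters.* Put $\gamma'=\delta/4$ and choose $r$ with $m_r\le m_*+\gamma'$. Call a cluster large if it has more than $d^r$ vertices. Each of its vertices is then joined to distance $r$.

Split $V$ into boundedly many classes within which the $r$-balls are disjoint. In each class, these connection events at centres of tree balls are dominated by independent events of probability $m_r$. By (G2) and Hoeffding's inequality, large clusters contain at most $(m_*+2\gamma')n$ vertices, except with probability $e^{-cn}$. The other clusters have independent signs and bounded size, so they contribute at most $\gamma'$ to $m$, with a similar exception.

Under $\pi^+$ these probabilities at most double, and $m\ge m_*-\gamma'$ except with probability $e^{-cn}$. Outside these exceptions, large minus clusters contain at most $2\gamma'n=\delta n/2$ vertices.

*Conclusion.* Suppose no minus cluster exceeds $\delta n/2$ and $|\mathcal C(U)|\ge k$. Then the clusters of some $U'\subseteq U$ have total size between $\min\{k,\delta n/2\}$ and $\delta n$. Therefore
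$$\mathbb P_{\pi^+}(|\mathcal C(U)|\ge k)\le C2^{|U|}e^{-ck}\qquad(k\le n).$$
Use $\pi_S\le e^{C_0|S|}\pi^+$, cap the resulting bound at $1$, and sum over $k$. ∎

Let $\zeta\in(0,1)$ solve $1-\zeta=e^{-b\theta\zeta}$.

**Lemma 7.** Consider the Ising model on a $b$-ary tree of height $\ell$ with arbitrary fixed leaf spins. If the root field satisfies $h^\ell<\zeta/2$, then the root is joined to a minus leaf by an open path with probability at least $\zeta/4$.

*Proof.* In the model on the subtree of $z$, let $a_z^\pm$ be the probability that $z$ is joined to a $\pm$ leaf. Put $s_z=a_z^++a_z^-$. The magnetization of $z$ in that model is $t_z=a_z^+-a_z^-$. Summing the Edwards–Sokal weights over the subtrees of the children $y$ gives
$$1-s_z=\frac{2\prod_y(1-\theta s_y)}{\prod_y(1+\theta t_y)+\prod_y(1-\theta t_y)}\le\prod_y\frac{1-\theta s_y}{\sqrt{1-\theta^2s_y^2}}\le\exp\Big(-\theta\sum_ys_y\Big).$$
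We used AM–GM and $|t_y|\le s_y$. Leaves have $s=1$, so by induction $s_z\ge\zeta$ everywhere. At the root, $2a^-=s-\tanh h^\ell\ge\zeta/2$. ∎

Let $\mu_j$ be the Ising measure on the $b$-ary tree of height $j$ and root $o$, with field $h_*$ at the leaves. These measures are consistent in $j$. Put
$$q_j=\max_{s=\pm1}\mu_j(h_o^j<a\mid\sigma_o=s)>0.$$

**Lemma 8.** $q_j^{1/j}\to0$ as $j\to\infty$.

*Proof.* We have $\mu_j(\tanh h^j_o)=\mu_j(\sigma_o)=\tanh h_*$, while $h_o^j\le\Gamma^j(\infty)\downarrow h_*$. Thus $h^j_o\to h_*$ in probability, and $q_j\to0$.

Choose $r$ with $\Gamma(a)-2\beta\theta^{r-1}\ge a$. If at most one vertex $y$ at level $r$ has $h_y^j<a$, then $h_o^{j+r}\ge\Gamma^r(a)-2\beta\theta^{r-1}\ge a$. Given the first $r$ levels, the subtrees below them are independent. Hence $q_{j+r}\le b^{2r}q_j^2$, and $q_j$ decays doubly exponentially. ∎

A *branch* of height $\ell$ is an induced subgraph of $G$ that is a complete $b$-ary tree of height $\ell$. Its root has one neighbour outside it, and its other non-leaf vertices have none.

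**Proposition 9.** For every $j\ge1$ there is $\ell_j\ge j$ with the following property. If $1\le|S|\le\delta_0n$ and $Z$ is the set of roots of disjoint branches of height $\ell_j$ that avoid $S$, then
$$\sum_{z\in Z}\pi_S(h^j_z<a)\le3q_j(|S|+|Z|).$$

*Proof.* Choose $i$ so large that replacing the leaf field $h_*$ by $\Gamma^i(\zeta/2)$ in the definition of $q_j$ gives a value at most $2q_j$. Put $\ell_j=j+i+\ell$, with $\ell$ chosen below. Let $U$ be the set of vertices $j+i$ levels below $Z$, and call $y\in U$ *low* if $h_y^\ell<\zeta/2$.

Condition on all spins except those at levels $1,\dots,\ell_j-1$ of the branch of $z$. If this branch has no low vertex, the fields induced at level $j$ are at least $\Gamma^i(\zeta/2)$. By monotonicity and Lemma 5(2),
$$\sum_{z\in Z}\pi_S(h^j_z<a)\lesssim2q_j|Z|+\sum_{y\in U}\pi_S(y\text{ is low}).$$

Next condition on all spins except those at levels $0,\dots,\ell-1$ of the subtree of $y\in U$. The parent of $y$ changes the law in Lemma 7 by a density that is at least $e^{-2\beta}$. So if $y$ is low, then with conditional probability at least $e^{-2\beta}\zeta/4$ its subtree contains $\ell$ vertices of $\mathcal C(U)$. These subtrees are disjoint, so Lemmas 5(2) and 6 give
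$$\sum_{y\in U}\pi_S(y\text{ is low})\lesssim\frac{4e^{2\beta}C_1}{\zeta\ell}\big(|S|+b^{j+i}|Z|\big).$$
Take $\ell$ large. ∎

## 4. A subcritical dual chain

### 4.1 Constants

Fix $\gamma_1\in(0,1)$ with $b\kappa^{1-\gamma_1}<1$. For an integer $R$ put
$$j=\lceil\gamma_1R\rceil,\qquad N=2Rdb^R,\qquad W=2\beta N\kappa^{R-j}+8\beta\theta^{R-1}.$$
The quantity $W$ is exponentially small in $R$. By Lemma 8 we can fix $R$ so that $R>j$ and
$$e^{C_0}\big[(R+2)W+100(2N+1)N^2q_j\big]\le\tfrac12.\tag{2}$$
Then put
$$L=R+\ell_j,\qquad K=4L+3,\qquad\gamma_2=\frac1{10(1+dK)}.$$
Take $\delta_1\le\delta_0$ such that (G1) holds with parameter $\gamma_2$ for sets of size at most $\delta_1n$.

A *block* is a connected set of at most $N$ vertices. The block dynamics has generator $\hat{\mathcal L}=\sum_{B\text{ block}}(E_B-I)$ and semigroup $\hat P_t$.

### 4.2 Frames

A *frame* is a pair $F=(S,H)$. Here $H$ is a subgraph of $G$ with $v(H)\le\delta_1n$ vertices and $e(H)$ edges. The set $S\subseteq V(H)$ of pins must contain every vertex of $H$-degree at least $3$. Write $\pi_F=\pi_S$, and define the integer weight
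$$\Phi(F)=|S|+v(H)+K\big(v(H)-e(H)\big).$$
By (G1), $\Phi(F)\ge|S|+v(H)/2$. So only the empty frame has weight $0$.

A frame is *heavy* if $\Phi>\delta_1n/4$, and *active* if it is neither empty nor heavy. An active frame has $v(H)\le\delta_1n/2$, so there is room to add boundedly many vertices to it. A frame is *tight* if no frame whose pin set contains $S$ has smaller weight.

**Lemma 10.** Let $(S,H)$ be active and tight.

1. Every unpinned vertex has $H$-degree $2$, and $\Phi\le C|S|$.
2. At least $|S|/4$ pins have $H$-degree at most $2$.
3. The subgraph of $G$ induced by the vertices within distance $L$ of $H$ consists of $H$ together with disjoint trees, one rooted at each vertex of $H$.

*Proof.* Deleting an unpinned vertex of degree $0$ or $1$ lowers $\Phi$. So does deleting an unpinned cycle component. Hence each component of $H-S$ is a path attached to $S$ by two edges. Deleting such a path with $k$ vertices changes $\Phi$ by $K-k$, so $k\le K$. Thus $v(H)\le(1+dK)|S|$, and item 1 follows.

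Next,
$$\sum_{u\in S}(\deg_Hu-2)=2(e(H)-v(H))\le2\gamma_2v(H)\le|S|/5.$$
If $k$ pins have degree at most $2$, the left side is at least $|S|-3k$. This gives item 2.

For item 3, take a breadth-first forest rooted at $V(H)$. Suppose an edge outside both $H$ and the forest has its two ends within distance $L$ of $H$. Add this edge and the forest paths from its ends to $H$, and pin every vertex of these paths. The weight changes by at most $(2L+2)+2L-K<0$, contradicting tightness. ∎

The fraction in item 2 does not depend on $K$. This is what allowed us to choose $K$ after $R$ and $L$.

### 4.3 Removing one pin

Fix an active tight frame $F=(S,H)$ and a pin $u$ with $\deg_Hu\le2$. Put $S_0=S\setminus\{u\}$. The *depth* of a vertex is its distance from $H$.

The component $H_u$ of $u$ in $H-S_0$ is a path or a cycle. Define the following sets.

- $Q$ consists of the vertices of $H_u$ at $H_u$-distance less than $R$ from $u$.
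- $B_u$ consists of $Q$ and its descendants of depth less than $R$ in the trees of Lemma 10(3).
- $Y_1$ consists of the descendants of $Q$ of depth $R$.
- $Y_2$ consists of the at most two vertices of $H_u\setminus Q$ adjacent to $Q$.

Put $Y=Y_1\cup Y_2$. Then $|B_u\cup Y|\le N$, and $B_u$ is a block whose outer boundary lies in $Y\cup S_0$. Since $B_u\cap S=\{u\}$, distinct pins give distinct blocks.

Let $\mathcal B_u$ be the event that $h_z^j<a$ for some descendant $z$ of $Q$ of depth $R-j$. It is a decreasing event determined by $\sigma_Y$. Call $u$ *good* if $\pi_{S_0}(\mathcal B_u)\le100Nq_j$.

**Lemma 11.** At least $|S|/8$ pins are good.

*Proof.* As $u$ varies, the vertices $z$ above number at most $N|S|$. They are roots of disjoint branches of height $\ell_j$ that avoid $S$. Each is used by at most two pins, because each vertex of $H$ lies in at most two of the sets $H_u$. Proposition 9 gives
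$$\sum_u\pi_S(\mathcal B_u)\le12Nq_j|S|.$$
So at most $|S|/8$ terms exceed $96Nq_j$. Finally $\pi_{S_0}(\mathcal B_u)\lesssim\pi_S(\mathcal B_u)$ by Lemma 5(4), and we conclude with Lemma 10(2). ∎

**Lemma 12.** If $u$ is good, there is a random frame $F'$ such that
$$\pi_F(E_{B_u}g)\lesssim\mathbb E\,\pi_{F'}(g)\quad\text{for every decreasing }g.$$
Moreover, $\Delta=\Phi(F')-\Phi(F)$ satisfies $|\Delta|\le2N$ and $\mathbb E\Delta\le-\frac12$.

*Proof.* Let $\psi(\sigma_Y)$ be $E_{B_u}\chi_u$ with the spins of $S_0$ set to $-1$. Put $w_y=2\beta\kappa^{R-j}$ for $y\in Y_1$ and $w_y=4\beta\theta^{R-1}$ for $y\in Y_2$. Then $\sum_yw_y\le W$.

*Step 1: a gradient bound.* We claim that if $\sigma_Y\notin\mathcal B_u$, then raising $\sigma_y$ from $-1$ to $+1$ lowers $\psi$ by at most $w_y$. Summing out the trees leaves an Ising model on $Q$ with external fields.

Let $y\in Y_1$. Since $\Gamma(a)\ge a$, all induced fields at depths $1,\dots,R-j$ are at least $a$, both before and after the change. The field at the ancestor of $y$ of depth $R-j$ changes by at most $2\beta$. Each further step towards $Q$ multiplies the change by at most $\kappa$. So a single field on $Q$ changes, by at most $w_y$. The derivative of $\psi$ in that field is a covariance, of modulus at most $1$.

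Let $y\in Y_2$. Then $Q$ is a path, and at most two fields change, each by $2\beta$, at distance $R-1$ from $u$. The claim follows from $\varphi'\le\theta$.

*Step 2: domination.* Put $\Xi=\mathbf 1_{\mathcal B_u}\sum_{y\in Y}\chi_y$. This function is decreasing, and raising a spin in a configuration of $\mathcal B_u$ lowers it by at least $1$. By Step 1, the function
$$\sum_yw_y\chi_y+\Xi-\psi$$
is therefore decreasing. Write $\mu=\pi_{S_0}$. Items 2, 3 and 4 of Lemma 5 give, in turn,
$$\begin{aligned}\mu(\chi_u)\big[\pi_S(E_{B_u}g)-\mu(g)\big]&\approx\operatorname{Cov}_\mu(g,\psi)\\&\lesssim\sum_yw_y\operatorname{Cov}_\mu(g,\chi_y)+\operatorname{Cov}_\mu(g,\Xi)\\&\lesssim\sum_yw_y\mu(\chi_y)\big[\pi_{S_0\cup\{y\}}(g)-\mu(g)\big]+\mu(\Xi)\big[\pi_{S_0\cup Y}(g)-\mu(g)\big].\end{aligned}$$
Define
$$p_y=\frac{w_y\mu(\chi_y)}{\mu(\chi_u)}\le e^{C_0}w_y,\qquad p_*=\frac{\mu(\Xi)}{\mu(\chi_u)}\le100e^{C_0}N^2q_j,\qquad p_0=1-p_*-\sum_yp_y .$$
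By (2), $p_0\ge0$. We have shown
$$\pi_S(E_{B_u}g)\lesssim p_0\,\pi_{S_0}(g)+\sum_yp_y\,\pi_{S_0\cup\{y\}}(g)+p_*\,\pi_{S_0\cup Y}(g).\tag{3}$$

*Step 3: the new frame.* Start from the frame $(S_0,H)$.

- With probability $p_0$, keep it. Then $\Delta=-1$.
- With probability $p_y$, add the tree path from $y$ to $H$ and pin both its ends. (The path is trivial if $y\in Y_2$.) Then $-1\le\Delta\le R+1$.
- With probability $p_*$, add the trees below $Q$ down to depth $R$ and pin all of $B_u\cup Y$. Then $-1\le\Delta\le2N$.

The new pin sets contain those in (3), so Lemma 5(4) gives the domination. Finally, (2) gives $\mathbb E\Delta\le-\frac12$. ∎

### 4.4 The chain

Define a continuous-time Markov chain $(F_t)$ on frames, with generator $\mathcal Q$, as follows.

- Empty and heavy frames are absorbing.
- An active non-tight frame $F$ jumps at rate $\Phi(F)$ to a fixed lighter frame whose pin set contains that of $F$.
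- In an active tight frame, each good pin triggers the jump of Lemma 12 at rate $1$.

**Proposition 13.** Let $\lambda_0=1/(16N^2)$. There is $c_1>0$ such that, on active frames,
$$\mathcal Qe^{\lambda\Phi}\le-c_1\lambda\Phi\,e^{\lambda\Phi}\qquad(0<\lambda\le\lambda_0).\tag{4}$$
For every frame $F$, every decreasing $g$ and every $s\le n$,
$$\pi_F(\hat P_sg)\lesssim\mathbb E_F\,\pi_{F_s}(g).\tag{5}$$

*Proof.* For a non-tight frame, (4) follows from $e^{-\lambda}-1\le-\lambda/2$. In a tight frame, each good pin contributes
$$\mathbb Ee^{\lambda\Delta}-1\le-\lambda/2+4N^2\lambda^2\le-\lambda/4.$$
There are at least $|S|/8\ge c\Phi$ good pins, which proves (4).

For (5), we first check that $\pi_F(\hat{\mathcal L}g)\lesssim(\mathcal Q\,\pi_\bullet(g))(F)$ for every frame $F$. By Lemma 5(5), every block contributes $\lesssim0$ to the left side. This settles absorbing frames. Together with Lemma 5(4), it also settles non-tight frames. For a tight frame, keep only the blocks of good pins and apply Lemma 12.

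Apply this inequality to the decreasing functions $\hat P_{s-r}g$. It gives $\frac d{dr}\mathbb E_F\,\pi_{F_r}(\hat P_{s-r}g)\gtrsim0$. Integrating over $r\in[0,s]$ proves (5). ∎

## 5. Proofs of Theorem 3 and Theorem 1(a)

Put $\delta_*=\min\{c_0,\lambda_0\delta_1/8\}$ and $p_v=\pi^+(\chi_v)$.

### 5.1 Exponentially warm starts

**Proposition 14.** For every $k$ there is a time $t=O(\log n)$ with the following property. Let $\pi^+(A)\ge e^{-\delta_*n}$. Let $g=\mathbf 1_A$ with $A$ decreasing, or $g=-\mathbf 1_A$ with $A$ increasing. Then for all $v$,
$$\pi^+(\chi_v\hat P_tg)\le p_v\,\pi^+(g)+n^{-k}\pi^+(A).$$

*Proof.* Let $\tau$ be the absorption time of the dual chain. Let $F^v$ be the frame consisting of the single pinned vertex $v$. By (4), the process $\exp(c_1\lambda_0s+\lambda_0\Phi(F_s))$, stopped at $\tau$, is a supermartingale. Starting from $F^v$, it follows that
$$\mathbb E\big[e^{\lambda_0\Phi(F_s)};\ F_s\text{ active}\big]\le Ce^{-c_1\lambda_0s},\qquad\mathbb E\big[e^{\lambda_0\Phi(F_s)/2};\ F_s\text{ heavy}\big]\le Ce^{-\delta_*n}.\tag{6}$$

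If $A$ is increasing, (5) gives $\pi_{F^v}(\hat P_t\mathbf 1_A)\gtrsim\mathbb P(F_t=\emptyset)\,\pi^+(A)$. By (6), this proves the claim for $C\log n\le t\le n$.

Now let $A$ be decreasing, and put $r_t(F)=\pi_F(\hat P_t\mathbf 1_A)/\pi^+(A)$ for $t\le n$. Our additive errors remain exponentially small after division by $\pi^+(A)$. By (1), Lemma 5(1) and the trivial bound $r_t\le e^{\delta_*n}$,
$$r_t(\emptyset)\le1+e^{-cn},\qquad r_t(F)\le2e^{C_0\Phi(F)},\qquad r_t(F)\le e^{\lambda_0\Phi(F)/2}\ \text{ for heavy }F.\tag{7}$$
Let $M_t\ge1$ be the least number such that $r_t\le M_te^{\lambda_0\Phi}$ on all frames.

Put $\lambda(s)=\frac12\lambda_0e^{c_1s}$ and $T=(\log2)/c_1$. By (4), $\exp(\lambda(s\wedge\tau)\Phi(F_s))$ is a supermartingale on $[0,T]$. Whether $F_T$ is active, empty or heavy, we have
$$r_t(F_T)\le M_t\exp\big(\lambda(T\wedge\tau)\Phi(F_T)\big);$$
the heavy case uses (7). So (5) gives
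$$r_{t+T}(F)\le2M_te^{\lambda_0\Phi(F)/2}.$$

Take the geometric mean of this bound and the middle bound of (7), giving the latter weight $\vartheta=\lambda_0/(2C_0)$. The result is
$$M_{t+T}\le2M_t^{1-\vartheta}.$$
Since $\log M_0\le\delta_*n$, we have $M_{t_0}\le C$ at a time $t_0=O(\log n)$ that does not depend on $A$. One more application of (5), with (6) and (7), gives
$$r_{t_0+s}(F^v)\le1+Ce^{-c_1\lambda_0s}+e^{-cn}.$$
Take $s=C\log n$. ∎

### 5.2 From blocks to single sites

**Lemma 15.** For every $k$ and $t=O(\log n)$ there is $t_1=O(\log n)$ such that, for all decreasing $g$ and all $v$,
$$\pi^+(\chi_vP_{t_1}g)\lesssim\pi^+(\chi_v\hat P_tg)+2n^{-k}\pi^+(|g|).$$

*Proof.* Write $\mathcal A\preceq\mathcal A'$ if $\pi^+(f\mathcal Ag)\lesssim\pi^+(f\mathcal A'g)$ for all decreasing $f,g$ bounded by $1$. Each $E_B$ preserves monotonicity and satisfies (1). So $\preceq$ is preserved under multiplication, on either side, by averages of products of the $E_B$ of polynomial expected length.

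Lemma 4 and (1) give $E_v\preceq I$. Deleting the updates outside a set $U$ one at a time therefore gives $P_s\preceq e^{s\mathcal L_U}$.

On a block $B$ with any boundary condition,
$$\operatorname{Cov}(f,e^{s\mathcal L_B}g)\le e^{-cs}\operatorname{osc}f\,\operatorname{osc}g,$$
because there are only finitely many such models up to isomorphism. By Lemma 4, this is at most $\frac12\operatorname{Cov}(f,g)$ at some constant time $s=T_1$. Integrating and using (1),
$$e^{T_1\mathcal L_B}\preceq\tfrac12(I+E_B).$$
Say that two blocks *conflict* if they meet or are adjacent. Operators of non-conflicting blocks commute. Hence $P_{T_1}\preceq\prod_B\frac12(I+E_B)$ for any family of pairwise non-conflicting blocks.

Now let each block ring at rate $2$ during $[0,t]$. Let $\Pi$ be the time-ordered product of the corresponding operators $\frac12(I+E_B)$, so that $\hat P_t=\mathbb E\,\Pi$. Give each ring a level, equal to one plus the largest level of an earlier conflicting ring (or $1$ if there is none).

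Counting chains of conflicting rings shows that some level exceeds $D$ with probability at most $Cn(Ct)^D/D!$. This is at most $n^{-k}$ for a suitable $D=O(\log n)$. If no level exceeds $D$, sorting the factors by level shows that $P_{DT_1}\preceq\Pi$. By (1), the remaining event contributes $\lesssim2n^{-k}\pi^+(|g|)$. Take $t_1=DT_1$. ∎

Combining Proposition 14, Lemma 15 and (1) gives
$$\pi^+\big(g\,(P_{t_1}\chi_v-p_v)\big)\le4n^{-k}\pi^+(A)$$
for every $A$ and $g$ as in Proposition 14. This inequality fails for the decreasing set $\{P_{t_1}\chi_v>p_v+4n^{-k}\}$ and for the increasing set $\{P_{t_1}\chi_v<p_v-4n^{-k}\}$, whenever they have positive measure. So both sets have measure less than $e^{-\delta_*n}$.

Let $\mathcal X$ be the union of these sets over $v$. Then
$$\pi^+(\mathcal X)\le2ne^{-\delta_*n}.\tag{8}$$
If $x\le y$ both lie outside $\mathcal X$, the monotone coupling satisfies
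$$\mathbb P(X^x_{t_1}\ne X^y_{t_1})\le\sum_v\big(P_{t_1}\chi_v(x)-P_{t_1}\chi_v(y)\big)\le8n^{1-k}.\tag{9}$$

### 5.3 Concentration at bounded times

Under the monotone coupling, a disagreement set grows at rate at most $d$ times its size. So the martingale $(P_{t-s}m)(X_s)$ has jumps of size at most $J=2e^{dt}/n$, occurring at total rate at most $n$. Consequently
$$\mathbb E_xe^{\lambda(m(X_t)-\mathbb E_xm(X_t))}\le e^{nt\lambda^2J^2}\qquad\text{for }|\lambda|J\le1 .$$
For fixed $\gamma$ and $T$ it follows that
$$\mathbb P_x\big(|m(X_t)-\mathbb E_xm(X_t)|>\gamma\big)\le e^{-cn}\qquad(t\le T).\tag{10}$$

The same martingale gives $\operatorname{Var}m(X_t)\le4te^{2dt}/n$. The mean magnetizations from the all-plus state and from a state with $\delta n$ minuses differ by at least $2\delta e^{-t}$. So these two laws are nearly singular at time $c\log n$, and the order $\log n$ in Theorem 1 is optimal.

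### 5.4 Proof of Theorem 3

Choose $\gamma_*\le m_*/10$ so small that
$$e^{4\beta d\gamma_*n}\sum_{i\le2\gamma_*n}\binom ni\le e^{\delta_*n/2}.$$
Let $\mathcal X'$ be the set of $y$ with $m(y)\ge m_*-\gamma_*$ that lie within Hamming distance $2\gamma_*n$ of $\mathcal X$. The nearby point of $\mathcal X$ has positive magnetization, and one flip changes $\pi$ by a factor at most $e^{2\beta d}$. So (8) gives $\pi^+(\mathcal X')\le2ne^{-\delta_*n/2}$.

Let $X^+$ start from the all-plus state. Its spin at $v$ is dominated by the dynamics in a ball around $v$ with frozen plus boundary. By (G2) and $m_r\downarrow m_*$, there is a constant $T_0$ with $\mathbb E\,m(X^+_{T_0})\le m_*+\gamma_*/2$. The law of $X_s^+$ is stochastically decreasing in $s$. Hence (10) gives
$$\mathbb P\big(m(X^+_s)>m_*+\gamma_*\big)\le e^{-cn}\qquad(s\ge T_0).$$

Couple $X=X^x$, $X^+$ and a chain $Y$ with $Y_0\sim\pi^+$ monotonically. By (1), the law of $Y_s$ is within $e^{-cn}$ of $\pi^+$ for $s\le e^{c_0n}$. Outside an event of probability $\mathbb P_x(m(X_s)<m_*-\gamma_*)+e^{-cn}$, we therefore have
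$$m(X_s),\,m(Y_s)\ge m_*-\gamma_*,\qquad m(X_s^+)\le m_*+\gamma_*,\qquad Y_s\notin\mathcal X'.$$
Since $X_s,Y_s\le X_s^+$, all three configurations are then within distance $2\gamma_*n$ of $Y_s$. So none of them lies in $\mathcal X$. By (9), they coalesce by time $s+t_1$ except with probability $16n^{1-k}$. As $k$ is arbitrary, the theorem follows. ∎

### 5.5 Proof of Theorem 1(a)

Let the minus set $S$ of $x$ have size at most $\delta n$, with $\delta\le\delta_0$. The measure $\pi_S$ is supported on configurations below $x$, and $\pi_S\le e^{C_0\delta n}\pi^+$. By monotonicity, (1) and (G3),
$$\mathbb P_x\big(m(X_{T_0})<m_*-\gamma_*\big)\le e^{C_0\delta n}\,\mathbb P_{\pi^+}\big(m(X_{T_0})<m_*-\gamma_*\big)\le e^{C_0\delta n-cn}.$$
Take $\delta$ small and apply Theorem 3. ∎

## 6. Proofs of Theorem 1(b) and (c)

Let $\nu_t$ be the law of $X_t$ started from $x$. Its relative entropy with respect to $\pi$ is initially at most $Cn$. By Jensen's and Pinsker's inequalities, it decreases at rate at least $2\sum_v\|\nu_t-\nu_tE_v\|^2$. So for every $T$ there is $s\in[T,2T]$ such that $\nu=\nu_s$ satisfies
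$$\sum_v\|\nu-\nu E_v\|\le Cn/\sqrt T.$$

For a set $B$ of bounded size, let $\Pi$ consist of a large constant number of sweeps of single-site updates in $B$. Then $\|\nu\Pi-\nu E_B\|\le\frac12\|\nu-\nu E_B\|$, and so
$$\|\nu-\nu E_B\|\le2\|\nu-\nu\Pi\|\le C\sum_{v\in B}\|\nu-\nu E_v\|.$$
Thus, for each $M$,
$$\frac1n\sum_{B\text{ connected},\ |B|\le M}\|\nu-\nu E_B\|\le C_M/\sqrt T.\tag{11}$$
By (10) and Theorem 3, it suffices to prove that, for some large constant $T$,
$$\nu(m)\ge m_*-\gamma_*/2.\tag{12}$$

### Proof of (b)

We may assume that $d$ is large in terms of $\eta$, since otherwise a large $C_\eta$ makes the claim vacuous. Put $\Theta=\beta d\ge1+\eta$ and $\bar\sigma_v=d^{-1}\sum_{u\sim v}\sigma_u$. The numbers $\bar\sigma_v$ have mean $m=m(\sigma)$, and by (G4),
$$\frac1n\sum_v(\bar\sigma_v-m)^2\le\frac4d.\tag{13}$$
Fix $\alpha=\alpha(\eta)\in(0,\frac18]$ such that $\tanh((1+\eta)z)\ge(1+\eta/2)z$ on $[0,2\alpha]$.

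*Step 1: the magnetization reaches $\alpha$.* We have $\mathcal Lm=\frac1n\sum_v\tanh(\Theta\bar\sigma_v)-m$. By (13) and Taylor's theorem,
$$\mathcal Lm\ge\tanh(\Theta m)-m-2\Theta^2/d.$$
Let $\epsilon=2A\min\{\beta,d^{-1/2}\}$ with $A=A(\eta)$ large. For large $d$ we have $\epsilon<\alpha$. We claim that $\mathcal Lm\ge c>0$ whenever $\epsilon/2\le m\le2\alpha$. There are three cases.

- If $\Theta\le8$, then $\mathcal Lm\ge\eta m/2-128/d$, and $m\ge A/d$.
- If $\Theta>8$ and $\Theta m\le2$, then $\mathcal Lm\ge\Theta(m/3-2\beta)$. Either $m\ge A\beta$, or $dm^2\ge A^2$ and then $\beta\le2/(dm)\le2m/A^2$.
- If $\Theta m>2$, then $dm^2\ge\min\{A^2,2A\}$. Chebyshev's inequality and (13) give $\mathcal Lm\ge\tanh1-\frac14-32/(dm^2)$.

In each case the claim holds for large $A$.

Let $m(x)\ge\epsilon$. By (10), the function $t\mapsto\mathbb E_xm(X_t)$ has derivative at least $c/2$ whenever $t\le2T$ and its value lies in $[\epsilon,3\alpha/2]$. For large $T$ it is therefore at least $3\alpha/2$ on $[T,2T]$. Hence $\nu(m\ge\alpha)=1-o(1)$.

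*Step 2: the tree recursion.* Fix $\sigma$ with $m(\sigma)\ge\alpha$. On directed edges define
$$h^0_{u\to v}=\infty\cdot\sigma_u,\qquad h^{r+1}_{u\to v}=\sum_{w\sim u,\ w\ne v}\varphi(h^r_{w\to u}).$$
Put $\alpha'=\alpha/(1+\eta/2)$ and $\gamma=(\alpha-\alpha')/4$. Let $W_1=\{u:\bar\sigma_u<\alpha-2\gamma\}$. Let $W_{r+1}$ be the set of vertices with more than $\gamma d$ neighbours in $W_r$.

By (13), $|W_1|\le n/(d\gamma^2)\le\gamma n/2$. By (G4) and induction, $|W_{r+1}|\le16|W_r|/(d\gamma^2)\le|W_r|/2$. So $|W_r|\le2^{-r}n$.

We claim that $\varphi(h^r_{u\to v})\ge\alpha\beta$ whenever $u\notin W_r$. For such $u$,
$$\sum_{w\sim u}\varphi(h^{r-1}_{w\to u})\ge\Theta(\alpha-2\gamma),$$
by definition if $r=1$ and by induction otherwise. Since $d\ge1/\gamma$, this gives $h^r_{u\to v}-\beta\ge\Theta\alpha'$. The integral formula for $\varphi$ then gives $\varphi(h^r_{u\to v})\ge\beta\tanh(\Theta\alpha')\ge\alpha\beta$, as claimed.

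Suppose $v$ is at distance more than $i$ from $W_r$ and its ball of radius $r+i$ is a tree. If $B$ is the interior of that ball, then
$$(E_B\sigma_v)(\sigma)\ge\tanh\big(d\varphi(\Gamma^{i-1}(\alpha\beta))\big).$$
The right side tends to $m_*$ as $i\to\infty$. Choose $i$ large, then $r$, then $T$. Now (G2), (11) and Step 1 give (12). ∎

### Proof of (c)

Apply (G1) with $\gamma=1/(4(d+1))$. The resulting $\delta$ depends only on $d$. Let $x$ have at most $\delta n/(4d)$ minuses.

*Step 1: the minus set stays small.* The configuration $x$ has at most $\delta n/4$ disagreeing edges. By (G1), any $y$ with exactly $\lfloor\delta n\rfloor$ minuses has at least $\delta n/2$. Reversibility gives
$$\mathbb P_x(X_t=y)\le\pi(y)/\pi(x)\le e^{-\beta\delta n/2}.$$
So the expected number of jumps out of such states by time $2T$ is at most $2Tn2^ne^{-\beta\delta n/2}$. For $\beta\ge2/\delta$ this is $o(1)$. Thus there are at most $\delta n$ minuses with $\nu$-probability $1-o(1)$.

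*Step 2: minus components are small.* Let $U_r$ be the union of the connected components of the minus set that have at least $r$ vertices. Put $\rho_r=\nu(|U_r|)/n$, and let $r\ge16$. A *piece* of $U_r$ is either a vertex of degree $1$ in $G[U_r]$, or a path of three vertices that all have degree $2$ there.

Suppose $|U_r|\le\delta n$, and let $n_1$ count its vertices of degree $1$. By (G1), at most $n_1+2\gamma|U_r|$ vertices have degree at least $3$. So all but $2(d+1)n_1+|U_r|/2$ vertices are centres of three-vertex pieces. Hence there are at least $\gamma|U_r|$ pieces.

Flipping a piece $B$ to plus multiplies $\pi$ by at least $e^{2\beta}$, because $(d-1)-1\ge1$ and $3(d-2)-2\ge1$. After the flip, $B$ is adjacent to $U_{r/4}$. So for each fixed vertex or three-vertex path $B$,
$$(\nu E_B)(B\text{ is a piece of }U_r)\le e^{-2\beta}\,(\nu E_B)(B\text{ is adjacent to }U_{r/4}).$$
Summing over $B$ and using (11),
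$$\rho_r\le C(d)e^{-2\beta}\rho_{r/4}+C/\sqrt T+o(1).$$
Choose $\beta_1(d)\ge2/\delta$ with $C(d)e^{-2\beta_1}\le\frac12$. For $\beta\ge\beta_1$ we obtain $\rho_{4^i}\le2^{1-i}+C/\sqrt T+o(1)$.

*Step 3: conclusion.* Let $B$ be the interior of a radius-$r$ tree ball around $v$. Reveal the minus components attached to its boundary. If they contain $v$, then $v\in U_r$. Otherwise $v$ is revealed to be plus or lies in a region with plus boundary, so its conditional mean is at least $m_r\ge m_*$. Thus
$$E_B\sigma_v\ge m_*-2E_B\mathbf 1\{v\in U_r\}.$$
By (G2) and (11), $\nu(m)\ge m_*-2\rho_r-C_r/\sqrt T-o(1)$. Taking $r=4^i$ large and then $T$ large gives (12). ∎

## 7. Escape from zero magnetization: proof of Theorem 2

By Theorem 1(b), $\epsilon=C_\eta/\sqrt d$ is sufficient. Let $\tau=\inf\{t:|m(X_t)|\ge\epsilon\}$. We will show that for every $x$ and $t$,
$$\mathbb P_x(\tau>t)\le\sqrt n\,e^{-ct}.\tag{14}$$

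**Evolution of the influences.** Let $x^v$ be $x$ with the spin at $v$ flipped. Put
$$D_vf(x)=\tfrac12x_v\big(f(x)-f(x^v)\big),\qquad t_u=\tanh(\Theta\bar x_u),\qquad J_{uv}=D_vt_u .$$
The flip rate at $u$ is $c_u=(1-x_ut_u)/2$, and $\mathcal Lf=\sum_u(t_u-x_u)D_uf$. The product rule $D_v(fg)(x)=f(x)D_vg(x)+D_vf(x)\,g(x^v)$ gives
$$D_v\mathcal Lf(x)=\mathcal LD_vf(x)-D_vf(x)+\sum_{u\sim v}J_{uv}(x)\,D_uf(x^v).\tag{15}$$

The monotone coupling shows that $e^{-t}/n\le D_vP_tm\le1$. Define
$$g_v=\sqrt{D_vP_tm},\qquad r_{uv}=\frac{g_v(x^u)}{g_v(x)},\qquad\mathcal G_t=\prod_vg_v^{1/n}.$$
Then $\mathcal G_0=n^{-1/2}$ and $0<\mathcal G_t\le1$. Use (15) and the identity $\mathcal L(g^2)=2g\mathcal Lg+\sum_uc_u(g(x^u)-g(x))^2$ to get
$$\frac{2(\partial_t-\mathcal L)g_v}{g_v}=-1+\sum_uc_u(r_{uv}-1)^2+\sum_{u\sim v}J_{uv}\frac{g_u(x^v)^2}{g_v(x)^2}.$$

By AM–GM, $\mathcal L\mathcal G/\mathcal G\le\frac1n\sum_v\mathcal Lg_v/g_v$. Average the last display over $v$, drop the squares with $u\not\sim v$, and apply AM–GM to the two $J$-terms of each edge. This yields
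$$\frac{2(\partial_t-\mathcal L)\mathcal G}{\mathcal G}\ge-1+\frac1n\sum_{uv\in E}\Big[c_u(r_{uv}-1)^2+c_v(r_{vu}-1)^2+2\sqrt{J_{uv}J_{vu}}\;r_{uv}r_{vu}\Big].\tag{16}$$

**The edge terms.** Every bracket in (16) is nonnegative. Suppose $|\Theta\bar x_u|,|\Theta\bar x_v|\le h$, and put $\omega=\frac12e^{-2h-4\beta}$. Then $c_u,c_v\ge\omega$ and $J_{uv},J_{vu}\ge2\beta\omega$.

For large $d$ we have $\beta\le\frac12$. The quadratic $(r-1)^2+(r'-1)^2+4\beta rr'$ is then convex, with minimum $4\beta/(1+2\beta)$ at $r=r'=1/(1+2\beta)$. So the bracket is at least
$$\frac{4\beta\omega}{1+2\beta}\ge2\beta e^{-2h-6\beta}.$$

Fix $\gamma=\gamma(\eta)>0$ with $(1-2\gamma)(1+\eta)>1$, and suppose $|m(x)|<\epsilon$. By (13), the mean square of the numbers $\Theta\bar x_v$ is at most $(C_\eta^2+4)\Theta^2/d$. So all but $\gamma n$ vertices satisfy $|\Theta\bar x_v|\le h$, where $h=\Theta\sqrt{(C_\eta^2+4)/(\gamma d)}$. At least $(1-2\gamma)dn/2$ edges join two such vertices. Hence the right side of (16) is at least
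$$-1+(1-2\gamma)\,\Theta\,e^{-A\Theta/\sqrt d},\tag{17}$$
where $A$ depends only on $\eta$.

Put $c_\eta=1/(2A)$, so that $1+\eta\le\Theta\le\sqrt d\log d/(2A)$. The function $\Theta e^{-A\Theta/\sqrt d}$ is log-concave, so its minimum on this interval is attained at an endpoint. As $d\to\infty$, the two endpoint values tend to $1+\eta$ and $\infty$. So for $d\ge d_0$, (17) is at least some $2c>0$.

**Conclusion.** We have shown that $\partial_t\mathcal G\ge\mathcal L\mathcal G+c\,\mathcal G$ on $\{|m|<\epsilon\}$. Thus $e^{cs}\mathcal G_{t-s}(X_s)$, stopped at $\tau$, is a nonnegative supermartingale on $[0,t]$. Therefore
$$1\ge\mathcal G_t(x)\ge e^{ct}n^{-1/2}\,\mathbb P_x(\tau>t),$$
which is (14).

So $\tau\le C\log n$ except with probability $n^{-k-1}$. Apply the strong Markov property at $\tau$, together with Theorem 1(b) or its spin-flipped version. This proves the first assertion of Theorem 2, with $w(x)=\mathbb P_x(m(X_\tau)>0)$.

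For a flip-invariant initial law, the average of $w$ is $\frac12$. By (G3), $\|\frac12(\pi^++\pi^-)-\pi\|\le e^{-cn}$. Since $k$ is arbitrary and the distance to $\pi$ is nonincreasing in time, the second assertion follows. ∎
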